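\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{mainprop}[maintheorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\tv}{{\textsc{tv}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Cutoff for Low-Temperature Glauber Dynamics from a Ground State}
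\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At low temperature, Glauber dynamics for the Ising model on the $n\times n$ torus needs exponential time to mix from a worst-case state, yet it is fast when started from a random ground state. We show that from this initial condition the dynamics exhibits cutoff, at every large enough inverse-temperature $\beta$. The cutoff is located at half the time it takes the magnetization to come within $n^{-2}$ of its limit. This time is $(\log n)^{2\pm\delta}$ and the window is at most $(\log n)^{1+\delta}$, where $\delta\to0$ as $\beta\to\infty$. Unlike at high temperature, the infinite-volume dynamics has no spectral gap. In its place we use a weak Poincar\'e inequality for monotone functions, proved by eroding a droplet one site at a time.
\end{abstract}
\maketitle

\section{Introduction}

Anyone who samples with a Markov chain gets to choose its starting state, and would like to know how long to run it from the state chosen. For the Ising model on the cycle, Lubetzky and Sly~\cite{LS21} answered this for several fast initial conditions, and Caddeo and Lubetzky~\cite{CL} answered it for all of them. In that setting a good choice saves a constant factor. Far more is at stake at low temperature in dimension $d\ge2$. There the worst-case mixing time on the torus $(\Z/n\Z)^d$ is exponential in $n^{d-1}$, while Gheissari and Sinclair~\cite{GS} proved that the dynamics mixes in time $n^{o(1)}$ from the \emph{random ground state}
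\[
\nu=\tfrac12\delta_{+}+\tfrac12\delta_{-}\,,
\]
where $+$ and $-$ are the two constant configurations.

In this paper we locate the mixing time from $\nu$ in two dimensions, up to lower order terms. Let $\pi$ be the plus phase on $\Z^2$, let $(X_t)$ be the continuous-time dynamics on $\Z^2$, and set
\[
\fm_t=\E_+[X_t(0)]-\pi(\sigma_0)\,,\qquad t_n=\tfrac12\inf\{t:\ \fm_t\le n^{-2}\}\,.
\]
Write $\tmix^\nu(\epsilon)$ for the first time at which the dynamics on the torus, started from $\nu$, is within total variation distance $\epsilon$ of equilibrium.

\begin{maintheorem}\label{thm:main}
For every $0<\delta<\frac12$ there exists $\beta_0(\delta)$ such that the following hold for Glauber dynamics for the Ising model on $(\Z/n\Z)^2$, for all $\beta\ge\beta_0$, $0<\epsilon<1$ and $n>N(\beta,\delta,\epsilon)$.
\begin{enumerate}[(i)]
\item Cutoff from a random ground state:
\[
\left|\tmix^\nu(\epsilon)-t_n\right|\le(\log n)^{1+\delta}\,.
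\]
\item Order of the mixing time: for some $C=C(\beta)$,
\[
\frac{(\log n)^2}{(\log\log n)^{C}}\le t_n\le(\log n)^{2+\delta}\,.
\]
\end{enumerate}
\end{maintheorem}

Taking $\delta=\frac13$ shows that $\tmix^\nu(\epsilon)/t_n\to1$ for every $\epsilon$ and every large $\beta$. That is, the dynamics has \emph{cutoff}.

It is instructive to compare this with high temperature, where the dynamics from all-plus has cutoff at the time when $\fm_t$ reaches $1/n$, the scale of the fluctuations of the average spin~\cite{LS16}. If $\fm_t$ decays exponentially, then that time agrees with $t_n$ to first order. At low temperature, however, Huse and Fisher~\cite{HF} predicted that rare large droplets slow the decay to $e^{-c\sqrt t}$, in which case $t_n$ is twice as large. The lower bound in this prediction is known up to logarithms.

\begin{maintheorem}[Bodineau and Martinelli~\cite{BM}]\label{thm:BM}
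For $\beta>\beta_c$ there is $C=C(\beta)$ such that, for all large $t$, two copies of the dynamics on $\Z^2$ started from independent samples of $\pi$ disagree at the origin at time $t$ with probability at least $\exp(-\sqrt t\,\log^Ct)$, under any coupling.
\end{maintheorem}

Under the monotone coupling this probability is at most $\fm_t$, which gives the lower bound in Part~(ii). In particular the decay is not exponential, whereas the proofs of cutoff at high temperature~\cite{LS13,LS16} rest on exponential decay. Our substitute is the following inequality. Let $\nabla_vf$ be the change in $f$ when the spin at $v$ is flipped, and let $\cE(f)=\sum_v\pi[(\nabla_vf)^2]$.

\begin{mainprop}\label{prop:wpi}
For every $0<\delta<\frac12$, every $\beta\ge\beta_0(\delta)$ and every large enough integer $A$, each increasing function $f$ of the spins in $[-A^4,A^4]^2$ with $|f|\le1$ satisfies
\[
\var_\pi(f)\le A^{1+\delta/3}\,\cE(f)+e^{-50A}\,.
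\]
\end{mainprop}

The proof conditions on the boundary of a droplet and removes its sites one at a time. For a monotone function, the FKG inequality lets each removal be paid for by a single spin flip, whatever the rest of the configuration is (Lemma~\ref{l:delete}). What remains is a deterministic problem: to shorten a contour by removing sites only, while losing almost no information about its shape. To pass from the decay of $\fm_t$ to total variation we use an $L^2$ bound and the Lov\'asz local lemma.

Most earlier work on low-temperature dynamics in the plane concerns boxes with plus boundary. Their mixing time was shown to be sub-exponential by Martinelli and Toninelli~\cite{MT}, quasi-polynomial by Lubetzky, Martinelli, Sly and Toninelli~\cite{LMST}, and recently polynomial by Ganguly and Gheissari~\cite{GG}. The last paper, which also proceeds through a weak Poincar\'e inequality, covers all $\beta>\beta_c$. It gives decay of the form $\exp(-t^c)$ for an unspecified $c>0$, and hence a poly-logarithmic bound on $\tmix^\nu$. An unspecified polynomial in Proposition~\ref{prop:wpi} would not yield cutoff, since our argument needs an exponent below $2$. Cutoff within a low-temperature phase is known on the complete graph~\cite{DLP}. We know of no earlier proof of cutoff from a ground state on a lattice below the critical temperature.

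Our proof is limited to large $\beta$ and to $d=2$. We conjecture that for all $\beta>\beta_c$ there is cutoff from $\nu$, at time $c(\beta)\log^2n$ when $d=2$ and at time $c(\beta,d)\log n$ when $d\ge3$.

\section{Contours and the restricted dynamics}

\subsection{Basic Notation}
The Ising measure $\pi_n$ on the torus gives $\sigma\in\{\pm1\}^{(\Z/n\Z)^2}$ a weight proportional to $\exp(\beta\sum_{uv}\sigma_u\sigma_v)$, the sum being over nearest neighbors. In the heat-bath Glauber dynamics each site has a rate-1 Poisson clock, and when it rings the spin is resampled given all others. We run all initial conditions with the same clocks and uniform variables (the \emph{updates}); this coupling preserves the order of configurations. Let $P_t$ be the semigroup on $\Z^2$, and $\mu_t$ the law at time $t$ on the torus started from all-plus. See~\cite{Martinelli,LP} for background. Distances and diameters are in the sup norm.

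Fix $\delta$, and set
\begin{gather*}
K=\lceil10/\delta\rceil,\qquad A=\lceil\log n\rceil,\qquad\ell=A^4,\qquad\Lambda=[-\ell,\ell]^2,\qquad b=\lceil100\beta^{-1}\log A\rceil,\\
m=20b,\qquad\rho=100Km,\qquad M=1000m,\qquad H=2KM,\qquad r=100H,\qquad R=1000r.
\end{gather*}
(For Proposition~\ref{prop:wpi}, take $n=\lfloor e^A\rfloor$.) Throughout, $\beta$ is large in terms of $\delta$, and $n$ is large in terms of both. The constant in $O(b)$ depends only on $\delta$, and $\kappa$ denotes a factor $e^{O(b)}$ that may change from line to line. Thus
\[
e^{-\beta b}\le A^{-100}\,,\qquad\text{whereas}\qquad\kappa\le A^{\delta/10}\,.
\]
A quantity is \emph{negligible} if it is $O(e^{-A^3})$.

A \emph{chain} is a nearest-neighbor path whose sites ring in succession. In a time interval of length at most $A^3$, a given site is an endpoint of a chain of $\lfloor\ell/2\rfloor$ steps with probability at most $e^{-\ell}$. Hence for $t\le A^3$, outside an event of negligible probability, $X_t(x)$ equals the spin computed by the dynamics in $x+\Lambda$ with plus boundary. We call this fact \emph{localization}. In particular $P_t\sigma_0$ is, up to a uniformly negligible error, an increasing function $f_t$ of the spins in $\Lambda$ with $|f_t|\le1$.

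\subsection{Contours}
Identify sites with unit squares. Two sites are \emph{adjacent} if they differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$, and clusters refer to this relation. The dual of this triangulation is a honeycomb lattice, obtained by splitting each vertex of the dual square lattice into two vertices joined by an edge of length zero. The edges separating plus from minus form disjoint cycles in it, the \emph{contours}. The length $|\omega|$ of a path counts its unit edges, and $p(D)=|\partial D|$ is the perimeter of a finite set $D$. Nothing below depends on which diagonal was chosen.

Under $\pi$, the contours form a gas of disjoint cycles with weights $e^{-2\beta|\gamma|}$. We use freely the Peierls bound and the cluster expansion~\cite{KP,FV}. The latter writes the logarithm of the partition function of any family of contours as a sum of weights $\Phi(C)$ over clusters $C$ of contours from the family, where $\sum_{C\ni x}|\Phi(C)|e^{\beta|C|}\le1$ for every dual vertex $x$.

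Let $\Omega^+$ and $\tilde\Omega$ be the sets of torus configurations whose minus clusters all have diameter at most $n/10$ and $R$, respectively. Both events are increasing. Put $\pi_n^+=\pi_n(\cdot\mid\Omega^+)$ and $\tilde\pi=\pi_n(\cdot\mid\tilde\Omega)$. These are contour gases with the same weights and with the corresponding bound on diameters. On $\Z^2$, let $\cI$ be the increasing event that no minus cluster of diameter greater than $R$, with its holes filled, comes within distance $1$ of $\Lambda$.

\begin{lemma}\label{l:static}
\begin{enumerate}[(a)]
\item The sets $\Omega^+$ and $-\Omega^+$ are disjoint, and $\pi_n(\Omega^+)\to\frac12$. Also, $\mu_t(\Omega^+)\to1$ uniformly in $t\le A^3$.
\item Under $\pi_n^+$, the spins in two translates of $\Lambda$ at distance at least $\ell$ are within negligible total variation distance of two independent samples of $\pi|_\Lambda$.
\item For every $\eta$ we have $\pi(\sigma_\Lambda=\eta\mid\cI)\le2\tilde\pi(\sigma_\Lambda=\eta)\le4\pi(\sigma_\Lambda=\eta)$.
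\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the Peierls bound. For $\mu_t$ we also use localization, and the fact that on $\Z^2$ the dynamics from all-plus dominates $\pi$.

The spins in a box are determined by the family $\Gamma$ of contours that border or surround it. The probability of a given $\Gamma$ is $\prod_{\gamma\in\Gamma}e^{-2\beta|\gamma|}$ times $\exp(-\sum\Phi(C))$. This sum is over the clusters containing a contour that borders or surrounds the box, or that meets $\Gamma$. In (b), contours longer than $\ell/10$ can be ignored, and then the two sums differ only in clusters of length at least $\ell/2$. In (c) it suffices to compare families $\Gamma$ with diameters at most $R$. The sums then differ only in clusters of length at least $R$, which contribute $O(\ell^2e^{-\beta R/2})=o(1)$. Finally, $\pi(\cI)\to1$.
\end{proof}

To \emph{sweep} a finite set $U$ is to list its sites by rows from top to bottom, and within each row from right to left. If $U_k$ is the set of the first $k$ sites, then
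\begin{equation}\label{eq:sweep}
\text{the edges of $\partial U_k$ facing up or right make up half of $\partial U_k$, and all belong to $\partial U$.}
\end{equation}
We write $\sigma^U$ for $\sigma$ with the spins in $U$ flipped.

\subsection{The restricted dynamics}
As is customary in the study of metastability (e.g.,~\cite{SS}), let $\tilde X_t$ be the dynamics on the torus that starts from all-plus and rejects every move out of $\tilde\Omega$. It is reversible for $\tilde\pi$. Only flips from plus to minus are ever rejected, so $X_t\le\tilde X_t$.

\begin{lemma}\label{l:restricted}
The restricted dynamics satisfies a log-Sobolev inequality with constant $\kappa$. Consequently, $\var_{\tilde\pi}(f)\le\kappa\,\cE(f)$ for every function $f$ of the spins in $\Lambda$, and there is a time $s\le\kappa A$ at which the law of $\tilde X_s$ is within total variation distance $n^{-40}$ of $\tilde\pi$.
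\end{lemma}
\begin{proof}
Consider first the contour dynamics of~\cite{FFG}, in which each contour dies at rate $1$ and is born at rate $e^{-2\beta|\gamma|}$ if there is room. Its Dirichlet form is
\[
\mathcal D(f)=\tilde\pi\Big[\sum_{\gamma\in\sigma}(f(\sigma)-f(\sigma\setminus\gamma))^2\Big].
\]
Anchor each contour at one of its vertices. For a rectangle $V$, let $c(V)$ be the least constant such that $\Ent f^2\le c(V)\mathcal D(f)$ for the contours anchored in $V$, given any configuration of the others. Path coupling, with a discrepancy at $\gamma$ weighted by $|\gamma|$, shows that each of these conditional chains has spectral gap at least $\frac12$. The log-Sobolev constant is at most a constant times the inverse gap times the logarithm of the inverse smallest probability~\cite{DS}. So $c(V)\le C_\beta R^8$ if the sides of $V$ are at most $R^4$.

For larger rectangles we use the bisection argument of Cesi~\cite{Cesi}. Suppose that the longer side of $V$ is $L>R^4$. Cut that side so as to cover $V$ by rectangles $V_1,V_2$ of length at most $3L/4$ that overlap in a strip of width $\lceil\sqrt L\rceil$ (two strips, if the side is periodic). By the cluster expansion, the joint law of the contours anchored in $V\setminus V_1$ and in $V\setminus V_2$ has density $1+O(1/L)$ with respect to the product of its marginals. By~\cite[Proposition~2.1]{Cesi}, this implies
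\[
\Ent_Vf^2\le(1+O(1/L))\,\E[\Ent_{V_1}f^2+\Ent_{V_2}f^2].
\]
Averaging over $\lfloor\sqrt L/20\rfloor$ coverings with disjoint overlaps gives $c(V)\le(1+O(L^{-1/2}))\max c(V_i)$. The product of these factors over all scales is bounded, so $\Ent_{\tilde\pi}f^2\le\kappa\mathcal D(f)$.

Next we compare $\mathcal D$ with the single-site Dirichlet form. Remove $\gamma$ by flipping its interior $U$ in the order of a sweep. The intermediate configurations $\sigma^{U_k}$ lie in $\tilde\Omega$, since all changes occur inside the outer boundary of one minus cluster. The edges of $\partial U_k\setminus\gamma$ lie on a horizontal seam of length at most $R+1$ through the current site. Together with~\eqref{eq:sweep}, this gives
\[
\tilde\pi(\sigma)\le\tilde\pi(\sigma^{U_k})\,e^{-2\beta(p(U_k)-2R-2)_+}\,.
\]
Every component of $\partial U_k$ meets the seam. So, given the current site, there are at most $C^{j+R}$ choices of $U_k$ with $p(U_k)=j$, for an absolute constant $C$. Given also $\sigma^{U_k}$, we recover $\sigma$, and there are $O(R^2)$ choices of $\gamma$. The paths have length at most $R^2$, so their congestion is at most $\kappa$. This proves the log-Sobolev inequality. The two consequences follow from Lemma~\ref{l:static}(c) and the standard mixing bound of~\cite{DS}.
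\end{proof}

\section{Eroding a droplet}

Throughout this section $g\ge0$ is a decreasing function of the spins in $\Lambda$. The goal is to bound the contribution to $\pi(g^2)$ of configurations with a large droplet.

\subsection{Irregular arcs}
An \emph{arc} is a simple path of the honeycomb lattice with a designated minus side. Let $E_\omega$ be the event that the sites along the minus side of $\omega$ are minus and those along its other side are plus. Call $\omega$ \emph{irregular} if it is of one of three types.
\begin{itemize}
\item \emph{Dense}: $\diam\omega\le R$ and $|\omega|>100R$.
\item \emph{Backtrack}: $\diam\omega\le R$, $|\omega|\le100R$, and $\omega$ is an excursion from a horizontal or vertical dual line that reaches distance at least $b$ from it.
\item \emph{Pocket}: $|\omega|\ge10r$, and a path of length at most $2r$ closes $\omega$ into a cycle whose interior is on the plus side of $\omega$.
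\end{itemize}

\begin{lemma}\label{l:irregular}
Summing over the irregular arcs in $2\Lambda$, we have $\sum_\omega\pi(g^2;E_\omega)\le A^{-10}\pi(g^2)+\kappa\,\cE(g)$.
\end{lemma}
\begin{proof}
Let $G$ be the event that all spins are minus on some set containing the minus side of $\omega$. By FKG, $\pi(g^2\mid E_\omega)\le\pi(g^2\mid G)$, so
\[
\pi(g^2;E_\omega)\le\frac{\pi(E_\omega)}{\pi(G)}\,\pi(g^2).
\]
For a dense arc, take the minus side together with a square ring of at most $5R$ sites around $\omega$. Then $\pi(G)\ge e^{-40\beta R}2^{-5R-3|\omega|}$ and $\pi(E_\omega)\le2e^{-2\beta|\omega|}$. For a pocket, take just the minus side. Flipping the interior of the cycle shows that $\pi(E_\omega)\le e^{-2\beta(|\omega|-2r)}\pi(G)$. In both cases the ratio is at most $e^{-\beta|\omega|}$, and these terms sum to at most $A^{-20}$.

For a backtrack, we may assume that $\omega$ lies to the right of a vertical line. Sweep the set $U$ bounded by $\omega$ and the line. By~\eqref{eq:sweep}, on $E_\omega$ flipping $U_k$ does not increase the total length of the contours, and flipping $U$ decreases it by at least $2b$. Telescoping $g(\sigma)-g(\sigma^U)$ gives
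\[
\pi(g^2;E_\omega)\le2e^{-4\beta b}\pi(g^2)+2R^2\sum_{v\in U}\pi[(\nabla_vg)^2]\,.
\]
At most $\kappa$ backtracks lie within distance $R$ of any site, and the lemma follows.
\end{proof}

A contour $\gamma$, with its minus side inside, is \emph{regular} if it has no irregular arc. In that case
\begin{equation}\label{eq:rect}
\begin{gathered}
\text{every arc of $\gamma$ of diameter at most $R$ has length $O(b)$, and stays within}\\
\text{distance $b$ of the axis-parallel rectangle spanned by its endpoints.}
\end{gathered}
\end{equation}

\subsection{Pinned boundaries}
For a finite set $D$, let $N(D)$ be the set of sites adjacent to a site on the other side of $\partial D$. Let $E_D$ be the event that $\sigma=-1$ on $N(D)\cap D$ and $\sigma=+1$ on $N(D)\setminus D$. On $E_D$, the boundary $\partial D$ is a union of contours of $\sigma$. Write $Z(N)=\pi(\sigma\equiv+1\text{ on }N)$. Flipping $D$ shows that
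\[
W(D):=\pi(E_D)=e^{-2\beta p(D)}Z(N(D))\,.
\]
Adding a site to $N$ decreases $Z(N)$ by a factor of at most $2$. Moreover,
\begin{equation}\label{eq:factor}
Z(N_1)Z(N_2)\le Z(N_1\cup N_2)\le2Z(N_1)Z(N_2)\,.
\end{equation}
The first inequality always holds, by FKG. The second holds if $|N_1|\le10A$ and $N_1,N_2$ are at distance at least $b$. To see this, expose the minus clusters that meet $N_2$. They reach a given $x\in N_1$ with probability at most $e^{-\beta b}$, also when some spins are conditioned to be plus. Hence conditioning in addition on plus spins in $N_2$ raises the probability that $\sigma_x=+1$ by at most $e^{-\beta b}$. Now multiply over the sites of $N_1$.

Set $F(D)=\pi(g^2\mid E_D)^{1/2}$.

\begin{lemma}\label{l:delete}
For every finite $D$ and $v\in D$,
\[
F(D)\le F(D\setminus\{v\})+12\,\pi\big[(\nabla_vg)^2\mid E_D\big]^{1/2}\,.
\]
\end{lemma}
\begin{proof}
Let $E$ be the event that $E_D$ holds and that $v$ and all sites of $D$ adjacent to $v$ are minus. The other sites adjacent to $v$ are already pinned to plus by $E_D$. We have $\pi(E)\ge2^{-7}W(D)$, and $F(D)^2\le\pi(g^2\mid E)$ by FKG.

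Let $E'$ be $E$ with the spin at $v$ changed to plus. All neighbors of $v$ are pinned, so flipping $v$ maps $\pi(\cdot\mid E)$ to $\pi(\cdot\mid E')$. Therefore
\[
\pi(g^2\mid E)^{1/2}\le\pi(g^2\mid E')^{1/2}+\pi[(\nabla_vg)^2\mid E]^{1/2}.
\]
Finally, $E'$ is $E_{D\setminus\{v\}}$ with some additional spins pinned to plus. So $\pi(g^2\mid E')\le F(D\setminus\{v\})^2$, again by FKG.
\end{proof}

\subsection{Finding a pole}
Let $\gamma$ be a regular contour with $\diam\gamma>R$ and $|\gamma|\le A$, and let $D$ be its interior. We first find a part of $D$ without narrow necks.

\begin{lemma}\label{l:leaf}
There are a set $J\subset D$, bounded by a cycle of diameter greater than $R$, and a point $o\in\gamma\cap\partial J$, with the following property. If $q\in\partial J$ is at distance more than $100r$ from $o$, then $q\in\gamma$, the sets $J$ and $D$ coincide within distance $r/2$ of $q$, and every point of $\gamma$ within distance $r$ of $q$ is joined to $q$ by an arc of $\gamma$ of diameter at most $r+2b$.
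\end{lemma}
\begin{proof}
A \emph{chord} is a path of length at most $2r$ that meets $\gamma$ exactly at its endpoints. It is \emph{essential} if both arcs into which it cuts $\gamma$ have diameter at least $10r$. As there are no pockets, essential chords lie inside $\gamma$. If there are none, take $J=D$, $\omega=\gamma$ and any $o\in\gamma$. Otherwise, let $\omega$ be a minimal arc cut off by an essential chord $\chi$, let $J$ be the interior of $\omega\cup\chi$, and let $o$ be an endpoint of $\chi$. Then $\diam\omega>R$, since otherwise~\eqref{eq:rect} would give $\diam\omega\le2r+2b$.

Let $q'\in\gamma$ be within distance $r$ of $q$. Follow a monotone path from $q$ to $q'$, and let $q=q_0,q_1,\dots$ be its successive points on $\gamma$. Suppose that $q_i$ is joined to $q$ by an arc of diameter at most $r+2b$, which then lies in $\omega$. The piece of the path from $q_i$ to $q_{i+1}$ is an edge of $\gamma$ or a chord. If it were an essential chord, it would lie inside $J$, as it is far from $\chi$, and would cut off a proper sub-arc of $\omega$. Hence $q_{i+1}$ is joined to $q$ by an arc of diameter at most $12r$, and~\eqref{eq:rect} improves this to $r+2b$. By induction the same holds for $q'$. In particular, the boundary of $D\setminus J$ does not come within distance $r$ of $q$.
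\end{proof}

Rotate so that a point of $\partial J$ farthest from $o=(x_o,y_o)$, at distance $\Delta\ge500r$, lies $\Delta$ to the right of $o$. Let
\[
\phi(y)=\max\{x:(x,y)\in J\}\,,
\]
with $\phi=-\infty$ on the other rows, and let $e_y$ be the right side of the site $(\phi(y),y)$. A row $y$ that meets $J$ is a \emph{foot} if
\[
\phi(y-j)\le\phi(y)-6b\qquad\text{for some }1\le j\le M.
\]
For $1\le k\le K$, it has \emph{level $k$} if
\[
\phi(y+j)\le\phi(y)-10km\qquad\text{for some }1\le j\le(2K-k)M.
\]
Every row has level $0$, and a row of level $k$ also has level $k-1$.

Start at a row maximizing $\phi$, and go up to the first row of level $K$ and down to the first foot. Along the way $\phi$ drops by at most $10Km$ plus $1/100$ of the distance traveled. Hence $\phi\ge x_o+400r$ on this range of rows. In this range choose a foot $u$ and a row $u'\ge u$ of level $K$ with $u'-u$ minimal. Then
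\begin{equation}\label{eq:slopes}
\begin{aligned}
\phi(y-j)&>\phi(y)-6b&&\text{for }u<y\le u',\ 1\le j\le M,\\
\phi(y+j)&>\phi(y)-10Km&&\text{for }u\le y<u',\ 1\le j\le KM.
\end{aligned}
\end{equation}
All these choices are made once and for all for each $D$.

\begin{lemma}\label{l:shape}
\begin{enumerate}[(a)]
\item If $y<y'<y''\le y+4H$ and $\phi(y')\ge x_o+300r$, then
\[
\phi(y')<\max\{\phi(y),\phi(y'')\}+3b.
\]
\item No row of $[u,u']$ of level $1$ lies in $[u,u+H]$, and $\phi(y)>\phi(u)-3b$ for $u<y\le u+H$.
\item Let $u+2b\le y\le u'-2b$. The edges of $\gamma$ that touch row $y$ within distance $2\rho$ of $e_y$ lie on an arc from $e_{y-2b}$ to $e_{y+2b}$ of diameter at most $3r$. Moreover, $(x,y)\in J$ whenever
\[
\phi(y)-2\rho\le x\le\min\{\phi(y-2b),\phi(y+2b)\}-2b\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
If (a) fails, consider the excursion of $\partial J$ to the right of the line $x=\phi(y')-3b+\frac12$ that contains $e_{y'}$. It is an arc of $\gamma$ and cannot cross the rows $y,y''$, so its endpoints are within distance $r$ of each other. The complementary arc contains $o$. By Lemma~\ref{l:leaf} the excursion has diameter at most $r+2b$, which contradicts~\eqref{eq:rect}.

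For (b), suppose that $y\le u+H$ has level $1$. Apply (a) with the middle row being whichever of $u,y$ has the larger $\phi$, and the outer rows being those given by the definitions of a foot and of level $1$. This is a contradiction. The second assertion is (a) with middle row $u$.

For (c), note that $|\phi(y\pm2b)-\phi(y)|\le10Km$ by~\eqref{eq:slopes}. By Lemma~\ref{l:leaf}, all the edges in question, as well as $e_{y\pm2b}$, lie on one arc of diameter at most $3r$. By~\eqref{eq:rect}, an edge of this arc that touches row $y$ must come between $e_{y-2b}$ and $e_{y+2b}$. The arc between these two edges crosses row $y$ an odd number of times, always to the right of $\min\phi(y\pm2b)-b$. The claim follows by parity.
\end{proof}

For $y$ as in (c), let $L_y\subset\Z$ consist of all $x<\phi(y)-\rho$ together with all $x$ such that $(x,y)\in J$. By (c) and~\eqref{eq:slopes},
\begin{equation}\label{eq:rows}
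(-\infty,\phi(y')-8b]\subset L_y\subset(-\infty,\phi(y)]\qquad\text{whenever }y+2b\le y'\le\min\{y+3m,u'\}.
\end{equation}

\subsection{The erosion}
We will cut a notch in $D$ at a row $y_*$, translate the boundary below it by $(-m,-m)$ one row at a time, and finally cut off the protrusion left at the foot. Translation preserves the fine structure of the boundary, and so costs no entropy. The location of the notch is another matter, since it may be impossible to recover from the eroded set. We therefore randomize it.

Let $\#_k(y)$ be the number of rows of level $k$ in $(u,y]$. Let $y^\circ\le u'$ be the first row at which $\#_k(y^\circ)\ge A^{1-k/K}$ for some $1\le k\le K$, and fix such a $k=k(D)$. Choose $y_*$ uniformly among the rows of level $k$ in $(u,y^\circ]$, and denote its law by $q_D$. Then
\begin{equation}\label{eq:levels}
q_D(y_*)\le A^{k/K-1}\,,\qquad\#_{k-1}(y^\circ)\le2A^{1-(k-1)/K}\,.
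\end{equation}

Set
\[
a=\phi(y_*)-3m,\qquad a'=\phi(u)-6b,\qquad z=y_*-m,\qquad y_1=z-m-1,\qquad y_2=u+m.
\]
Let $y_0+1$ be the first row above $y_*$ with $\phi\le a$, and let $y_3-1$ be the first row below $u$ with $\phi\le a'$. Thus
\[
u-M<y_3\le u<y_2<y_1<z<y_*\le y_0<y_*+H.
\]
Delete the following sites of $J$ from $D$, in the order of a sweep.
\begin{enumerate}
\item In the rows $y_1<y\le y_0$, the sites with $x>a$.
\item In the rows $y_2<y\le y_1$, the sites with $x\in L_y\setminus(L_{y+m}-m)$.
\item In the rows $y_3\le y\le y_2$, the sites with $x>a'$.
\end{enumerate}
This yields sets $D=S_0\supset S_1\supset\dots\supset S_T$, where $S_{i+1}=S_i\setminus\{v_i\}$.

Let $\hat y$ denote the point of $[u,y_*]$ nearest to $y$. By~\eqref{eq:slopes} and Lemma~\ref{l:shape}, every deleted site $(x,y)$ has $|x-\phi(\hat y)|\le\rho/4$. So $T\le\rho A$, the deleted sites are far from $D\setminus J$, and changes of perimeter may be computed with the sets $L_y$ in place of the rows of $D$.

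\begin{lemma}\label{l:energy}
We have $p(S_i)\le p(D)$ for all $i$, and $p(S_T)\le p(D)-2b$.
\end{lemma}
\begin{proof}
Deleting a site whose right and upper neighbors are absent does not increase the perimeter. This covers stage~(1).

Let $D^{(y)}$ be the set obtained once all rows above $y$ have been treated. For $y_2\le y<y_1$ we compare it with $D^{(z-1)}$, whose row $z$ is $(-\infty,a]$ by~\eqref{eq:rows}. Let $\iota_j\ge1$ be the number of endpoints of $L_j$, and let $\eta_j=|L_j\triangle L_{j+1}|$. Let $\lambda_j$ be the size of $L_j$, normalized so that $(-\infty,x]$ has size $x$; note that $\eta_j\ge\lambda_j-\lambda_{j+1}$. Between rows $z$ and $y$, the boundary of $D^{(z-1)}$ has length
\[
(\lambda_{z-1}-a)+\sum_{j=y+1}^{z-1}\iota_j+\sum_{j=y}^{z-2}\eta_j\,.
\]
In $D^{(y)}$, row $z$ is followed by $m$ rows equal to $(-\infty,a]$, then by $L_{z-1}-m,\dots,L_{y+m+1}-m$, and then by $L_y$. By~\eqref{eq:rows} we have $(-\infty,a]\subset L_{z-1}-m$ and $L_{y+m+1}-m\subset L_y$. So the corresponding length is
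\[
m+(\lambda_{z-1}-m-a)+\sum_{j=y+m+1}^{z-1}\iota_j+\sum_{j=y+m+1}^{z-2}\eta_j+(\lambda_y-\lambda_{y+m+1}+m)\,.
\]
Subtracting,
\[
p(D^{(y)})-p(D^{(z-1)})=\Big(m-\sum_{j=y+1}^{y+m}\iota_j\Big)+\Big(\lambda_y-\lambda_{y+m+1}-\sum_{j=y}^{y+m}\eta_j\Big)\le0\,.
\]

Now consider the passage from $D^{(y)}$ to $D^{(y-1)}$ in stage~(2), and let
\[
c=\max\{\phi(y+m),\phi(y+m+1)\}-m.
\]
The new rows $y$ and $y+1$ lie in $(-\infty,c]$. By~\eqref{eq:rows}, the old rows $y$ and $y-1$ contain $(-\infty,c]$. While sites with $x>c$ are being deleted, their right and upper neighbors are absent, so the perimeter stays at most $p(D^{(y)})$. Read the remaining deletions backwards. They add to $D^{(y-1)}$ sites whose left and lower neighbors are present, so the perimeter stays at most $p(D^{(y-1)})$.

At the start of stage~(3), row $y_2+1$ ends at $\phi(y_2+m+1)-m<\phi(u)+6b-m\le a'$. Hence the perimeter again does not increase. No remaining site lies directly above, below or to the right of the set deleted in this stage. So its deletion lowers the perimeter by at least twice the number of columns it meets. By Lemma~\ref{l:shape}(b,c), it contains the $b$ sites of row $y_2$ with $a'<x\le\phi(u)-5b$.
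\end{proof}

Suppose that $S$ is the set just before or just after the deletion of a site $v$ in row $y$. Let
\[
\cZ=\{(x,y'):\ y-2\le y'\le y_0+2,\ |x-\phi(\hat y')|\le\rho\}.
\]
Then $N(S)$ and $N(D)$ coincide outside $\cZ$. In the rows of $\cZ$ between $\max\{y,y_2\}+2$ and $y_1-1$, the boundary of $S$ is that of $D$ translated by $(-m,-m)$.

\begin{lemma}\label{l:weight}
We have $W(D)\le\kappa W(S_i)$ for all $i$, and $W(D)\le\kappa e^{-4\beta b}W(S_T)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:energy}, it suffices to show that $Z(N(D))\le\kappa Z(N(S))$. Let $N_2=N(D)\setminus\cZ$. Let $N_1$ be the part of $N(D)\cap\cZ$ in the rows from $\max\{y,y_2\}+2m$ to $z-m$, which may be empty. By Lemma~\ref{l:shape}(c), these sets are at distance at least $b$.

The set $N(S)$ consists of $N_1-(m,m)$, of $N_2$, and of sites within distance $O(b)$ of $v$ or of $e_{y_*}$. There are only $O(b)$ sites of the last kind. Indeed, in these two places $\partial S$ is made up of $O(b)$ edges along the straight cuts, and of edges of $\gamma$ or of its translate, which number $O(b)$ by Lemma~\ref{l:leaf} and~\eqref{eq:rect}. By~\eqref{eq:factor} and translation invariance,
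\[
Z(N(D))\le2Z(N_1)Z(N_2)\le\kappa Z(N(S))\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:load}
Fix a configuration $\sigma$ and a site $v$. Consider the pairs $(D,y_*)$ whose erosion deletes $v$ and for which $\sigma\in E_S$, where $S$ is the set just before or just after that deletion. The sum of $q_D(y_*)$ over these pairs is at most $\kappa A^{1/K}$.
\end{lemma}
\begin{proof}
We may fix the rotation, the value of $k(D)$, and the choice between ``before'' and ``after''. Let $y$ be the row of $v$.

\emph{Each value of $y_*$ occurs for at most $\kappa$ sets $D$.} Suppose that $y_*>y+3H$. By Lemmas~\ref{l:leaf} and~\ref{l:shape}(c), we can cut $\gamma$ into consecutive arcs $\omega_1,\omega_2,\omega_3,\omega_4$ as follows. The arc $\omega_2$ runs in $\cZ$ from $e_{y+2M}$ to $e_{y_*-3m}$. The arcs $\omega_1$ and $\omega_3$ have diameter at most $3r$ and contain the rest of $\gamma\cap\cZ$. Then $\omega_2-(m,m)$ and $\omega_4$ are contained in $\partial S$, so they are arcs of contours of $\sigma$.

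The arc $\omega_1$ has length $O(b)$ and is within distance $O(b)$ of $v$, so there are $\kappa$ choices for it. We then read off $\omega_2$ by following a contour of $\sigma$, stopping within $O(b)$ steps of its first visit to row $y_*-4m$. There are $\kappa$ choices for $\omega_3$. Finally, we read off $\omega_4$ by following a contour of $\sigma$ until it reaches the start of $\omega_1$. If $y_*\le y+3H$, a single short arc replaces $\omega_1,\omega_2,\omega_3$.

\emph{At most $\kappa A^{1-(k-1)/K}$ values of $y_*$ occur.} Discard the $O(b)$ values with $y_*\le y+3H$, and fix the edge $e_{y+2M}$, for which there are $O(b)$ choices. Let $\zeta$ be the contour of $\sigma$ through $e_{y+2M}-(m,m)$. For every remaining pair we have $\zeta\subset\partial S$, and $\omega_2-(m,m)$ is an initial piece of $\zeta$. Let $(\bar D,\bar y_*)$ be a pair with the largest $\bar y_*$, and let $\bar\phi$ and $\bar e$ be its profile and its edges. Let $(D,y_*)$ be a pair with $y_*\le\bar y_*-3H$. We claim that the row $y'=y_*-4m$ has level $k-1$ for $\bar D$.

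The arc $\omega_2$ of $D$ is an initial piece of that of $\bar D$. By Lemma~\ref{l:shape}(c) it follows that
\[
\phi(y')\le\bar\phi(y')\le\phi(y')+\rho.
\]
Choose $j\le(2K-k)M$ with $\phi(y_*+j)\le\phi(y_*)-10km$. The edge $\bar e_{y_*+j+m}-(m,m)$ lies on $\zeta$, so the site on its minus side belongs to $S\subset D$. By~\eqref{eq:slopes} for $\bar D$, this site is within distance $r/2$ of $e_{y_*}$, and hence belongs to $J$. Therefore
\[
\bar\phi(y_*+j+m)\le\phi(y_*+j)+m\le\phi(y_*)-10km+m\le\bar\phi(y')-10(k-1)m\,.
\]
As $j+5m\le(2K-k+1)M$, this proves the claim. The second bound in~\eqref{eq:levels}, applied to $\bar D$, now bounds the number of values of $y_*$. The first bound in~\eqref{eq:levels} completes the proof.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:wpi}}}]
For a set $D$ as above and any $y_*$, Lemma~\ref{l:delete}, the Cauchy--Schwarz inequality and Lemma~\ref{l:weight} give
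\[
\pi(g^2;E_D)=W(D)F(D)^2\le\kappa e^{-4\beta b}\pi(g^2;E_{S_T})+\kappa A\sum_{i<T}\pi\big[(\nabla_{v_i}g)^2;E_{S_i}\big]\,.
\]
Average over $y_*$ and sum over all such $D\subset2\Lambda$. Apply Lemma~\ref{l:load}, with $v$ the last deleted site in the case of the first term. The total is at most
\[
\kappa A^{1/K}\big(A^9e^{-4\beta b}\,\pi(g^2)+A\,\cE(g)\big)\,.
\]

If $\cI$ fails, consider the outer boundary of an offending minus cluster. It is longer than $A$ with probability at most $e^{-60A}$. Otherwise it lies in $2\Lambda$, and it either has an irregular arc or is regular. Together with Lemma~\ref{l:irregular}, we obtain
\begin{equation}\label{eq:hardy}
\pi(g^2;\cI^c)\le2A^{-10}\pi(g^2)+\kappa A^{1+1/K}\cE(g)+e^{-60A}\|g\|_\infty^2\,.
\end{equation}

Now let $f$ be as in the proposition, and set $h=(f-\tilde\pi(f))_+$ and $g=(\tilde\pi(f)-f)_+$. Then $h$ is increasing, $g$ is decreasing, and $\cE(g)\le\cE(f)$. By FKG, $\pi(h^2)\le\pi(h^2\mid\cI)$. Hence Lemmas~\ref{l:static}(c) and~\ref{l:restricted} give
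\[
\pi(h^2)+\pi(g^2;\cI)\le2\var_{\tilde\pi}(f)\le\kappa\,\cE(f)\,.
\]
Add~\eqref{eq:hardy}, and absorb its first term in the left-hand side. Since $\var_\pi(f)\le\pi(h^2+g^2)$ and $\kappa A^{1/K}\le A^{\delta/3}$, the proposition follows.
\end{proof}

\section{Upper bounds}

\subsection{Decay of the magnetization}
Set $w=A^{1+\delta/2}$. The next lemma says that $\fm_t$ cannot stall for longer than $w$.

\begin{lemma}\label{l:decay}
For all $0\le t\le A^3/2$ we have $\fm_{t+w}\le A^{-20}\fm_t+n^{-30}$.
\end{lemma}
\begin{proof}
Let $\fc_t=\Cov_\pi(\sigma_0,P_t\sigma_0)=\var_\pi(P_{t/2}\sigma_0)$. The function $P_t\sigma_0-\pi(\sigma_0)$ has mean zero and is at most $\fm_t$. So its $L^1$ norm is at most $2\fm_t$, and
\begin{equation}\label{eq:cm}
\fc_t\le2\fm_t\,.
\end{equation}
We have $-\frac d{dt}\fc_t\ge c_\beta\,\cE(P_{t/2}\sigma_0)$ for some $c_\beta>0$. Applying Proposition~\ref{prop:wpi} to $f_{t/2}$ gives
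\[
\fc_t\le-C_\beta A^{1+\delta/3}\tfrac d{dt}\fc_t+e^{-40A}\qquad(t\le A^3).
\]
By Gr\"onwall's inequality,
\begin{equation}\label{eq:cdecay}
\fc_{t+w/2}\le A^{-30}\fc_t+e^{-40A}\,.
\end{equation}

It remains to bound $\fm$ by $\fc$. Let $s\le w/2$ be as in Lemma~\ref{l:restricted}. By localization and the inequality $X_s\le\tilde X_s$,
\[
\fm_{t+s}\le\tilde\pi(f_t)-\pi(f_t)+3n^{-40}=\Cov_\pi(\psi,f_t)+3n^{-40},
\]
where $\psi$ is the density of $\tilde\pi|_\Lambda$ with respect to $\pi|_\Lambda$. By Lemma~\ref{l:static}(c) we have $0\le\psi\le2$, so $\sum_{x\in\Lambda}\sigma_x-\psi$ is increasing. By FKG, $\Cov_\pi(\psi,f_t)\le\sum_{x\in\Lambda}\Cov_\pi(\sigma_x,f_t)$. Also $\Cov_\pi(\sigma_x,P_t\sigma_0)\le\fc_t$, by reversibility and Cauchy--Schwarz. Thus $\fm_{t+s}\le|\Lambda|\fc_t+4n^{-40}$ whenever $t+s\le A^3$. Use this at time $t+w/2$, together with~\eqref{eq:cm}, \eqref{eq:cdecay} and the fact that $\fm_t$ is decreasing.
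\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}, Part (ii)}}]
Iterating Lemma~\ref{l:decay} $A$ times gives $2t_n\le Aw\le(\log n)^{2+\delta}$. The lower bound was deduced from Theorem~\ref{thm:BM} in the introduction.
\end{proof}

In particular $w<2t_n\le A^3/4$. Since $\fm_{2t_n}=n^{-2}$, Lemma~\ref{l:decay} yields
\begin{equation}\label{eq:window}
\fm_{2t_n+w}\le2A^{-20}n^{-2}\,,\qquad\fm_{2t_n-w}\ge\tfrac12A^{20}n^{-2}\,.
\end{equation}

\subsection{The $L^2$ distance}
We will use the following form of the Lov\'asz local lemma, due to Haeupler, Saha and Srinivasan~\cite{HSS}. Suppose that events $B_x$ are determined by independent variables, that each has probability at most $p$, and that each shares variables with at most $d$ of the events, where $pd\le\frac1{10}$. Then every event $E$ that shares variables with at most $d$ of the $B_x$ satisfies
\begin{equation}\label{eq:LLL}
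\P\big(E\mid\textstyle\bigcap_xB_x^c\big)\le2\P(E)\,.
\end{equation}

\begin{lemma}\label{l:L2}
At time $t=t_n+w/2$, the dynamics on the torus started from $\tilde\pi$ is at total variation distance $o(1)$ from $\pi_n^+$.
\end{lemma}
\begin{proof}
Let $Q$ be the transition kernel over $[0,t]$, conditioned on there being no chain of $\lfloor\ell/2\rfloor$ steps in that interval. The conditioning has a negligible effect in total variation. It is invariant under time reversal, and each update is a self-adjoint operator, so $Q$ is self-adjoint in $L^2(\pi_n)$. Let $h$ be the density of $\tilde\pi Q$ with respect to $\pi_n$.

Run $X$ from all-plus and $Y$ from $\pi_n$, with the same updates, up to time $\tau=2t$. Let $\cS$ be the event that neither half of $[0,\tau]$ contains a chain of $\lfloor\ell/2\rfloor$ steps, and let $\cG=\cS\cap\{X_\tau\in\tilde\Omega\}$. The event $\tilde\Omega$ is increasing, and $Y_0$ is independent of the updates. Therefore
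\[
\|h\|_2^2=\frac{\P(Y_0\in\tilde\Omega,\ Y_\tau\in\tilde\Omega\mid\cS)}{\pi_n(\tilde\Omega)^2}\le\frac{\P(\cG)}{\P(\cS)\,\pi_n(\tilde\Omega)}\,.
\]
On the other hand, $\pi_n(\tilde\Omega)=\P(Y_\tau\in\tilde\Omega)\ge\P(\cG)\,\P(X_\tau=Y_\tau\mid\cG)$. Hence
\begin{equation}\label{eq:L2}
\|h\|_2^2\le\frac{1+o(1)}{\P(X_\tau=Y_\tau\mid\cG)}\,.
\end{equation}

The event $\cG$ is very unlikely, but conditioning on it has little effect locally. Let $\hat X(x)$ and $\hat Y(x)$ be the spins at $x$ at time $\tau$, computed in $x+\Lambda$ with plus boundary. On $\cS$ they equal $X_\tau(x)$ and $Y_\tau(x)$. Let $B_x$ be the event that a chain forbidden by $\cS$ starts at $x$, or that $x$ lies in a minus cluster of $\hat X$ of diameter greater than $R$. Then $\cG=\bigcap_xB_x^c$, and $B_x$ depends only on the updates within distance $2\ell$ of $x$. By localization, monotonicity and the Peierls bound, $\P(B_x)\le A^{-90}$. So~\eqref{eq:LLL} applies for each value of $Y_0$, with $d=O(A^8)$. By Lemma~\ref{l:static}(b) and~\eqref{eq:window},
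\[
\P(X_\tau\ne Y_\tau\mid\cG,\ Y_0\in\Omega^+)\le2\sum_x\P\big(\hat X(x)\ne\hat Y(x)\mid Y_0\in\Omega^+\big)\le n^2\fm_\tau+o(1)=o(1)\,.
\]
Since $\P(Y_0\in\Omega^+\mid\cG)=\pi_n(\Omega^+)\to\frac12$, the bound~\eqref{eq:L2} gives $\|h\|_2^2\le2+o(1)$.

Let $h^+$ be the density of $\pi_n^+$. Lemma~\ref{l:restricted} and monotonicity give $\tilde\pi Q(\Omega^+)\ge\mu_{s+t}(\Omega^+)-o(1)$, which tends to $1$. Hence
\[
\|h-h^+\|_2^2=\|h\|_2^2-\frac{2\,\tilde\pi Q(\Omega^+)-1}{\pi_n(\Omega^+)}\to0\,.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}, Part (i), Upper bound}}]
Let $t=t_n+w/2$. By reversibility and monotonicity, the density of $\mu_{s+t}$ with respect to $\pi_n$ is increasing (cf.~\cite{PW}). So the event $B=\{\sigma\in\Omega^+:\mu_{s+t}(\sigma)>\pi_n^+(\sigma)\}$ is increasing, and
\[
\|\mu_{s+t}-\pi_n^+\|_\tv=\big(1-\mu_{s+t}(\Omega^+)\big)+\mu_{s+t}(B)-\pi_n^+(B)\,.
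\]
Since $X_s\le\tilde X_s$, Lemmas~\ref{l:restricted} and~\ref{l:L2} give $\mu_{s+t}(B)\le\pi_n^+(B)+o(1)$. Hence the distance tends to $0$. By spin-flip symmetry and Lemma~\ref{l:static}(a), $\tmix^\nu(\epsilon)\le s+t\le t_n+w$, and $w\le(\log n)^{1+\delta}$.
\end{proof}

\section{Lower bounds}

Let $t=t_n-w/2$ and $\fm=\fm_{2t}$. Our test function is a sum of local likelihood statistics. Let $p$ be the law of $X_t|_\Lambda$ for the dynamics on $\Z^2$ from all-plus, and let $q=\pi|_\Lambda$. Define
\[
\xi=\frac{p-q}{p+q}\,,\qquad\theta=\sum_\eta\frac{(p(\eta)-q(\eta))^2}{p(\eta)+q(\eta)}\,.
\]
Then $|\xi|\le1$, and
\begin{equation}\label{eq:xi}
\E_p\xi-\E_q\xi=\E_p\xi^2+\E_q\xi^2=\theta\,.
\end{equation}

\begin{lemma}\label{l:theta}
We have $\theta\ge\fm/20$.
\end{lemma}
\begin{proof}
Let $f=f_t-\pi(\sigma_0)$, so that $|f|\le2$. Up to negligible errors, $\E_pf-\E_qf$ equals $\fm$ and $\E_qf^2$ equals $\fc_{2t}$. By~\eqref{eq:cm} and~\eqref{eq:window}, we get $\E_qf^2\le3\fm$. Considering the cases $p\le3q$ and $p>3q$ shows that $p+q\le4q+4(p-q)^2/(p+q)$ pointwise. By Cauchy--Schwarz,
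\[
(1-o(1))\,\fm^2\le\theta\sum_\eta\big(p(\eta)+q(\eta)\big)f(\eta)^2\le\theta\,(12\fm+16\theta)\,,
\]
which is impossible if $\theta<\fm/20$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:main}, Part (i), Lower bound}}]
Place $N\ge n^2/(100\ell^2)$ translates $\Lambda_i$ of $\Lambda$ in the torus, at mutual distance at least $3\ell$, and let $\Xi(\sigma)=\sum_i\xi(\sigma_{\Lambda_i})$. Up to negligible errors, the spins in these boxes are pairwise independent with law $p$ under $\mu_t$, by localization. By Lemma~\ref{l:static}(b), the same holds under $\pi_n^+$ with law $q$. By~\eqref{eq:xi}, the means of $\Xi$ under the two measures differ by $N\theta+o(1)$, and both variances are at most $N\theta+o(1)$. By Lemma~\ref{l:theta} and~\eqref{eq:window},
\[
N\theta\ge A^{12}/4000\to\infty\,.
\]
Let $B$ be the set of $\sigma\in\Omega^+$ at which $\Xi$ exceeds the average of the two means. Chebyshev's inequality and Lemma~\ref{l:static}(a) give $\mu_t(B)\to1$ and $\pi_n(B)\to0$. Thus $\P_\nu(X_t\in B\cup-B)\to1$, while $\pi_n(B\cup-B)\to0$. It follows that $\tmix^\nu(\epsilon)\ge t_n-w/2$, as required.
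\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} T.~Bodineau and F.~Martinelli, \emph{Some new results on the kinetic Ising model in a pure phase}, J. Stat. Phys. \textbf{109} (2002).

\bibitem{CL} P.~Caddeo and E.~Lubetzky, \emph{The noisy voter model with general initial conditions}, arXiv:2507.16188.

\bibitem{Cesi} F.~Cesi, \emph{Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields}, Probab. Theory Related Fields \textbf{120} (2001).

\bibitem{DS} P.~Diaconis and L.~Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. \textbf{6} (1996).

\bibitem{DLP} J.~Ding, E.~Lubetzky and Y.~Peres, \emph{Censored Glauber dynamics for the mean field Ising model}, J. Stat. Phys. \textbf{137} (2009).

\bibitem{FFG} R.~Fern\'andez, P.~A. Ferrari and N.~L. Garcia, \emph{Loss network representation of Peierls contours}, Ann. Probab. \textbf{29} (2001).

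\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

\bibitem{GG} S.~Ganguly and R.~Gheissari, \emph{Polynomial mixing for 2D Ising with plus boundary conditions}, arXiv:2611.31180.

\bibitem{GS} R.~Gheissari and A.~Sinclair, \emph{Low-temperature Ising dynamics with random initializations}, arXiv:2106.11296.

\bibitem{HSS} B.~Haeupler, B.~Saha and A.~Srinivasan, \emph{New constructive aspects of the Lov\'asz local lemma}, J. ACM \textbf{58} (2011).

\bibitem{HF} D.~A. Huse and D.~S. Fisher, \emph{Dynamics of droplet fluctuations in pure and random Ising systems}, Phys. Rev. B \textbf{35} (1987).

\bibitem{KP} R.~Koteck\'y and D.~Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986).

\bibitem{LP} D.~A. Levin and Y.~Peres, \emph{Markov Chains and Mixing Times}, 2nd ed., American Mathematical Society, 2017.

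\bibitem{LMST} E.~Lubetzky, F.~Martinelli, A.~Sly and F.~L. Toninelli, \emph{Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality}, J. Eur. Math. Soc. \textbf{15} (2013).

\bibitem{LS13} E.~Lubetzky and A.~Sly, \emph{Cutoff for the Ising model on the lattice}, Invent. Math. \textbf{191} (2013).

\bibitem{LS16} E.~Lubetzky and A.~Sly, \emph{Information percolation and cutoff for the stochastic Ising model}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem{LS21} E.~Lubetzky and A.~Sly, \emph{Fast initial conditions for Glauber dynamics}, arXiv:1701.06042.

\bibitem{Martinelli} F.~Martinelli, \emph{Lectures on Glauber dynamics for discrete spin models}, Lecture Notes in Math. \textbf{1717}, Springer, 1999.

\bibitem{MT} F.~Martinelli and F.~L. Toninelli, \emph{On the mixing time of the 2D stochastic Ising model with ``plus'' boundary conditions at low temperature}, Comm. Math. Phys. \textbf{296} (2010).

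\bibitem{PW} Y.~Peres and P.~Winkler, \emph{Can extra updates delay mixing?}, Comm. Math. Phys. \textbf{323} (2013).

\bibitem{SS} R.~H. Schonmann and S.~B. Shlosman, \emph{Wulff droplets and the metastable relaxation of kinetic Ising models}, Comm. Math. Phys. \textbf{194} (1998).

\end{thebibliography}
\end{document}
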